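\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{theor}{Theorem}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{re}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\ee{{\mathbf e}}

\begin{document}
\title{On K-stability of quasi-smooth Fano weighted hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a well formed quasi-smooth Fano hypersurface of dimension $n\geq 2$, degree $d$ and index $I$ in the weighted projective space with weights $a_0\leq\ldots\leq a_{n+1}$. Johnson and Koll\'ar found K\"ahler--Einstein metrics on many such hypersurfaces of index one. We prove that all hypersurfaces of index one, and more generally of index at most $a_0$, are K-stable and hence K\"ahler--Einstein. This follows from a lower bound for the stability threshold, which gives K-stability whenever $d\geq 2a_{n+1}$ and $Id<(n+1)a_0a_{n+1}$. The last inequality is asymptotically sharp.
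\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. Let $n\geq 2$ and let $a_0\leq a_1\leq\ldots\leq a_{n+1}$ be positive integers. Consider a hypersurface
$$
X=\{f=0\}\subset\PP(a_0,\ldots,a_{n+1})
$$
of degree $d$. It is called {\it quasi-smooth} if $f$ and its partial derivatives have no common zero in $\CC^{n+2}\setminus\{0\}$. It is called {\it well formed} if any $n+1$ of the weights are coprime and $X$ meets the singular locus of the ambient space in codimension at least two in $X$. In this paper a {\it weighted hypersurface} is always quasi-smooth and well formed. Such a variety has cyclic quotient singularities, and
$$
\mathcal O_X(-K_X)\cong\mathcal O_X(I),\qquad I=a_0+\ldots+a_{n+1}-d,
$$
see \cite{IF}. So $X$ is Fano exactly when $I>0$. The number $I$ is the {\it index} of $X$.

Is every Fano weighted hypersurface of index one K-stable? In the language of K\"ahler--Einstein metrics this problem goes back to Johnson and Koll\'ar \cite{JK1,JK2}. They listed all such hypersurfaces in dimensions two and three, and constructed a metric when $d<\frac{n+1}{n}a_0a_1$. Their list of threefolds consists of 48 infinite series and 4442 sporadic families, and their method applies to 1936 of the sporadic ones. The case of surfaces was completed in \cite{Ar,CPS1,CPS2}. The case of the 95 families of terminal threefolds was completed by Campo and Okada~\cite{CO}. Fujita~\cite{Fu1} proved K-stability of smooth hypersurfaces of degree $n+1$ in $\PP^{n+1}$.

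The results in arbitrary dimension that are known to us need restrictions on the weights. Sano and Tasin first studied hypersurfaces whose degree is divisible by all the weights~\cite{ST1}. Then they proved the bound $\delta(X)\geq (n+1)a_r/(Id)$ for the stability threshold when some weight $a_r>1$ divides~$d$, see~\cite{ST2}. Campo, Fujita, Sano and Tasin~\cite{CFST} treated hypersurfaces with many weights equal to one. In particular, they solved the problem when at most two weights exceed one.

We solve the problem in general. Assuming only $d\geq 2a_{n+1}$, we prove that
\begin{equation}\label{bound}
\delta(X)\geq\min\left\{\frac{(n+1)a_0a_{n+1}}{Id},\ \frac{n+1}{n}\right\},
\end{equation}
see Theorem~\ref{main}. It follows that every Fano weighted hypersurface of index $I\leq a_0$ is K-stable, see Theorem~\ref{one}. This includes every member of the Johnson--Koll\'ar list.

We estimate $\delta(X)$ by barycenters of Okounkov bodies. The use of flags for this purpose is due to Abban and Zhuang~\cite{AZ}, and the relation between $\delta(X)$ and Okounkov bodies goes back to Blum and Jonsson~\cite{BJ}. Flags on a covering of a weighted hypersurface were used in~\cite{ST2}, and weighted blowups were combined with convex geometry in~\cite{CFST}. Our proof differs from these in three ways. We resolve the projection from the coordinate point of the largest weight and work on the resolution, see Section~\ref{cov}. We pull $X$ back by a general polynomial map with a prescribed fiber, which produces a smooth variety. Finally, the points lying on lines of the projection contained in $X$ are treated by passing to the lowest homogeneous component of $f$ along the line. The last two steps are carried out in Section~\ref{pol}.

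In the last section we show that the condition $d\geq 2a_{n+1}$ can not be dropped and that the first term in (\ref{bound}) is asymptotically sharp.

\section{Valuations}

Let $X$ be a Fano weighted hypersurface. Put
$$
R=\CC[x_0,\ldots,x_{n+1}]/(f)=\bigoplus_{m\geq0}R_m.
$$
This ring is a domain, $R_m=H^0(X,\mathcal O_X(m))$, and
\begin{equation}\label{hilb}
\dim R_m=Vm^n+o(m^n),\qquad V=\frac{d}{n!\,a_0\ldots a_{n+1}}.
\end{equation}
By a {\it divisorial valuation} we mean a positive multiple of the order of vanishing along a prime divisor on a normal birational model. We denote the log discrepancy of such a valuation $v$ by $A_X(v)$. For a nonzero $g\in R_m$ we write $v(g)$ for the value of $v$ on the $\QQ$-Cartier divisor of $g$. Define
$$
\Sigma_m(v)=\max\sum_j v(g_j),\qquad S(v)=I\lim_{m\to\infty}\frac{\Sigma_m(v)}{m\dim R_m}.
$$
The maximum is taken over all bases $\{g_j\}$ of $R_m$, and $m$ runs over sufficiently divisible integers. By \cite{BJ} the limit exists, and the {\it stability threshold} of $X$ equals
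$$
\delta(X)=\inf_v\frac{A_X(v)}{S(v)},
$$
where $v$ runs over divisorial valuations. We use the following known facts.

\begin{theor}\label{known}
Let $X$ be a Fano variety with klt singularities and $\delta(X)>1$. Then

(i) $X$ is uniformly K-stable, and so it is K-stable \cite{FO,BJ,Fu2};

(ii) $X$ admits a singular K\"ahler--Einstein metric \cite{LTW};

(iii) the group $\Aut(X)$ is finite \cite{BX}.
\end{theor}

Let $\ee_1,\ldots,\ee_n$ be the standard basis of $\RR^n$. Take a total order on $\ZZ^{n-1}$ which is compatible with addition and makes $\ee_1,\ldots,\ee_{n-1}$ positive. Extend it to $\ZZ^{n-1}\times\RR$ by comparing the last coordinates when the first $n-1$ coordinates agree. We call the resulting order {\it admissible}.

Let $q$ be a smooth closed point of an $n$-dimensional variety $U$. Fix local coordinates $u_1,\ldots,u_n$ at $q$ and an admissible order. For a nonzero $g\in\mathcal O_{U,q}$ denote by $\nu(g)$ the least exponent in the Taylor series of $g$. The map $\nu$ extends to a valuation $\CC(U)^\times\rightarrow\ZZ^n$.

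\begin{lem}\label{local}
Let $v$ be a divisorial valuation whose center on $U$ contains $q$. Then there is $\lambda\in\RR_{\geq0}^n$ such that $\lambda_1+\ldots+\lambda_n=A_U(v)$ and
$$
v(g)\leq\langle\lambda,\nu(g)\rangle\qquad\text{for all nonzero }g\in\mathcal O_{U,q}.
$$
\end{lem}
\begin{proof}
Put $A=A_U(v)$. First we show that
\begin{equation}\label{max}
v(g)\leq A\max_l\nu(g)_l.
\end{equation}
This is clear for units. Let $g(q)=0$. The monomials of $g$ generate a finitely generated ideal. On a finite set of exponents our order is induced by a vector of positive integer weights. Hence there are weights for which the lowest homogeneous component of $g$ is a multiple of $u^{\nu(g)}$. Rescale the coordinates with these weights. Lower semicontinuity of the log canonical threshold in families~\cite{DK} gives
$$
\lct_q(g)\geq\lct_q\left(u^{\nu(g)}\right)=\frac1{\max_l\nu(g)_l}.
$$
Since $\lct_q(g)\,v(g)\leq A$, we obtain (\ref{max}).

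The vectors $A\nu(g)-v(g)(1,\ldots,1)$ form a semigroup. By (\ref{max}) it does not meet the open negative orthant. The same is true for its positive rational multiples, and therefore for the closed convex cone generated by it. By the separation theorem there is $\lambda'\in\RR^n_{\geq0}$ with $\sum\lambda'_l=1$ which is nonnegative on this cone. Take $\lambda=A\lambda'$.
\end{proof}

The next lemma is standard.

\begin{lem}\label{ext}
Let $\pi\colon Y\rightarrow Z$ be a finite surjective morphism of irreducible varieties, where $Z$ is normal. Let $q'\in Y$ be a closed point and let $v$ be a divisorial valuation whose center on $Z$ contains $\pi(q')$. Then $v$ extends to a divisorial valuation of $\CC(Y)$ whose center contains $q'$.
\end{lem}
\begin{proof}
Let $Y'$ be the normalization of $Z$ in a Galois closure of $\CC(Y)$. Extend $v$ to $\CC(Y')$. The extension is divisorial, and its center contains a point over $\pi(q')$. The Galois group is transitive on fibers of $Y'\rightarrow Z$. So after conjugation this point lies over $q'$. It remains to restrict the valuation to~$\CC(Y)$.
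\end{proof}

\section{Coverings}\label{cov}

In this section and the next one we assume $d\geq 2a_{n+1}$. We use the notation
$$
e=a_0,\qquad a=a_{n+1},\qquad z=x_{n+1},\qquad B=\frac{d}{(n+1)ae}.
$$
Write $d=ka+c$, where $0\leq c<a$. Then $k\geq2$ and
\begin{equation}\label{B}
B\geq\frac{2}{(n+1)e}.
\end{equation}
We have $f=\sum_{l=0}^kf_l(x_0,\ldots,x_n)z^l$.

\begin{lem}\label{normal}
After a graded change of coordinates one of the following holds:

1) $c=0$ and $f_k=1$;

2) $c>0$ and $f_k=x_j$ for some $j\leq n$ with $a_j=c$.
\end{lem}
\begin{proof}
Quasi-smoothness at $(0,\ldots,0,1)$ means that $f$ contains a monomial $z^l$ or $z^lx_j$ with $j\leq n$. Recall that $a_j\leq a$. If $c=0$, this monomial involves only variables of weight $a$, and a linear change of these variables gives 1). If $c>0$, the monomial is $z^kx_j$ with $a_j=c$. Then we take $f_k$ as a new coordinate instead of~$x_j$.
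\end{proof}

Let $(z:w)$ be coordinates on $\PP^1$. Put
$$
F=\sum_{l=0}^kf_l\,z^lw^{k-l},\qquad
\widehat Z=\{F=0\}\subset(\CC^{n+1}\setminus\{0\})\times\PP^1.
$$
The hypersurface $\widehat Z$ is smooth. For $w\neq0$ this follows from quasi-smoothness, and for $w=0$ from Lemma~\ref{normal}. The group $\CC^\times$ acts on $\widehat Z$ with weights $a_0,\ldots,a_n,a,0$. The quotient $Z$ is a normal irreducible projective variety. For sufficiently divisible $m$ the forms $w^{m/a}g(x,z/w)$, $g\in R_m$, have no common zero on $\widehat Z$. They define a birational morphism $Z\rightarrow X$. Below we also write $z$ for the affine coordinate $z/w$ on $\PP^1$.

\begin{de}
Let $\CC[s,y_1,\ldots,y_n]$ be a polynomial ring with positive integer weights, where $\deg s=1$. Let $G=(G_0,\ldots,G_n)$ be its homogeneous elements of degrees $a_0,\ldots,a_n$ whose only common zero is the origin. Put
$$
\widetilde f=f(G_0,\ldots,G_n,z),\qquad \widetilde R=\CC[s,y_1,\ldots,y_n,z]/(\widetilde f).
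$$
We call $G$ a {\it covering} if $\widetilde R$ is a domain.
\end{de}

For a covering $G$ the map $G\colon\CC^{n+1}\rightarrow\CC^{n+1}$ is finite and flat. Let $N$ be its degree. Then $\widetilde R$ is a free graded $R$-module of rank $N$. Denote by $Y$ the quotient of $(G\times\mathrm{id})^{-1}(\widehat Z)$ by $\CC^\times$. It is an irreducible variety, and $Y\rightarrow Z$ is finite and surjective. Since $\deg s=1$, the open subset $\{s\neq0\}$ of $Y$ is the hypersurface
$$
U=\{F(G(1,y);z,w)=0\}\subset\CC^n\times\PP^1.
$$
We regard homogeneous elements of $\widetilde R$ as rational functions on $U$ by putting $s=1$.

From now on we fix a divisorial valuation $v$ of $\CC(X)$ and a closed point $q$ of its center on $Z$. Let $(p;\zeta)\in\widehat Z$ represent $q$, where $p=(p_0,\ldots,p_n)\neq0$ and $\zeta\in\PP^1$. Put
$$
\eta=1\quad\text{if }\zeta\neq\infty,\qquad\qquad \eta=1/z\quad\text{if }\zeta=\infty.
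$$
If $g\in\widetilde R_m$, then $g^a\eta^m$ is regular at all points of $U$ over $q$.

\begin{lem}\label{disc}
Let $q'$ be a smooth point of $U$ over $q$. There is a divisorial valuation $v'$ of $\CC(U)$ whose center contains $q'$ such that

1) $v(g)=v'(g)+\frac ma v'(\eta)$ for all nonzero $g\in R_m$;

2) $A_U(v')+\frac Ia v'(\eta)\leq A_X(v)$.
\end{lem}
\begin{proof}
Let $v'$ be the extension of $v$ given by Lemma~\ref{ext}. Consider the image of $q$ in $X$. If $\zeta\neq\infty$, choose $i$ with $p_i\neq0$. Then $g^{a_i}/x_i^m$ is a local equation of $a_i\dv(g)$ at this image, and $G_i$ is a unit at $q'$. If $\zeta=\infty$, then $g^a/z^m$ is a local equation of $a\dv(g)$. This proves 1).

Let $\Omega$ be the contraction of $\Res(dx_0\wedge\ldots\wedge dx_n\wedge dz/f)$ with the Euler vector field. Take a ratio $h$ of nonzero homogeneous elements of $R$ with $\deg h=I$. Then $\Omega/h$ is a rational $n$-form on $X$ with divisor $-\dv(h)$. Its pullback to $U$ is
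$$
\pm\frac{\mathrm{Jac}(G)}{h}\,\Res\frac{dy_1\wedge\ldots\wedge dy_n\wedge dz}{\widetilde f}.
$$
Near $q'$ the last residue is $\eta^{k-2}$ times a generator of the canonical sheaf of $U$. Indeed, if $\zeta=\infty$, then $dz=-\eta^{-2}d\eta$ and $\eta^k\widetilde f$ is a local equation of $U$.

For a rational top form, the sum of the log discrepancy of a valuation and its value on the divisor of the form does not depend on the model. This sum is also preserved when the valuation is extended to a finite field extension, see the proof of \cite[Proposition~5.20]{KM}. Hence
$$
A_X(v)-v(h)=A_U(v')+v'(\mathrm{Jac}(G))+(k-2)v'(\eta)-v'(h).
$$
By 1) we have $v(h)-v'(h)=\frac Iav'(\eta)$. The functions $\mathrm{Jac}(G)$ and $\eta$ are regular at $q'$, and $k\geq2$. This proves 2).
\end{proof}

Consider the following data:
\begin{itemize}
\item a covering $G$ and smooth points $q_1,\ldots,q_M\in U$ over $q$;
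\item an admissible order and local coordinates at each $q_i$, which define valuations $\nu_1,\ldots,\nu_M$;
\item a linear form $\omega$ in the first $n-1$ coordinates of $\RR^n$ with nonnegative integer coefficients;
\item a polytope $\Delta\subset\RR^n_{\geq0}$.
\end{itemize}
For a nonzero $g\in\widetilde R_m$ put
$$
\widehat\nu_i(g)=\nu_i(g)+\frac{m-\omega(\nu_i(g))}{a}\,\nu_i(\eta).
$$

\begin{de}\label{good}
We call these data {\it good} if the following conditions hold for all $m$ and all nonzero $g\in\widetilde R_m$.

(a) For each $i$ we have $\nu_i(\eta)\in\ZZ\ee_n$, and $g^a\eta^{m-\omega(\nu_i(g))}$ is regular at $q_i$.

(b) The least of the vectors $\widehat\nu_1(g),\ldots,\widehat\nu_M(g)$ lies in $m\Delta$.

(c) $M\vol(\Delta)=NV$.

(d) All coordinates of the barycenter $\xi$ of $\Delta$ are at most $B$, and $\omega(\xi)\leq\frac n{n+1}$.
\end{de}

\begin{prop}\label{est}
If good data exist, then
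$$
S(v)\leq\max\left\{IB,\ \frac n{n+1}\right\}A_X(v).
$$
\end{prop}
\begin{proof}
Let $v_i$ be the valuation given by Lemma~\ref{disc} for $q_i$. Let $\lambda^{(i)}$ be the vector given by Lemma~\ref{local} for $v_i$ and $\nu_i$. For a nonzero $g\in\widetilde R_m$ put
$$
\widetilde v(g)=\min_i\left(v_i(g)+\frac mav_i(\eta)\right)\geq0.
$$
Consider the linear forms
$$
\ell_i=\langle\lambda^{(i)},\cdot\,\rangle+\frac{v_i(\eta)}a\,\omega.
$$
They are nonnegative on $\Delta$. Applying Lemma~\ref{local} to the regular function from (a), we get
\begin{equation}\label{lin}
\widetilde v(g)\leq\ell_i(\widehat\nu_i(g))\qquad\text{for all }i.
\end{equation}

{\it Step 1.} We claim that for all linearly independent families $\{g_j\}$ in $\widetilde R_m$ we have
\begin{equation}\label{sum}
\sum_j\widetilde v(g_j)\leq m^{n+1}\vol(\Delta)\sum_{i=1}^M\ell_i(\xi)+o(m^{n+1}),
\end{equation}
where the error term does not depend on the family.

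Let $\iota(g)$ be the lexicographically least of the pairs $(\widehat\nu_i(g),i)$. By (b) its first entry lies in $m\Delta$. Once $m$, $i$ and the first $n-1$ coordinates of $\widehat\nu_i(g)$ are fixed, the last coordinate lies in a fixed coset of $\ZZ$. So $\iota$ takes finitely many values on $\widetilde R_m\setminus\{0\}$. The sum of $\ell_i(\gamma)$ over all its values $(\gamma,i)$ is bounded by Riemann sums for the integrals $\int_{m\Delta}\ell_i$. Hence it is at most the right hand side of (\ref{sum}).

By (a) the passage from $\nu_i$ to $\widehat\nu_i$ preserves the order in each degree. So if $g$ and $g'$ are linearly independent and $\iota(g)=\iota(g')$, we can increase $\iota(g)$ by subtracting a multiple of $g'$ from $g$. Arrange the family so that $\widetilde v(g_1)\geq\widetilde v(g_2)\geq\ldots$ For $j=2,3,\ldots$ subtract from $g_j$ multiples of the preceding elements until $\iota(g_j)$ differs from all preceding values. No $\widetilde v(g_j)$ drops below its initial value. Thus we may assume that the values $\iota(g_j)$ are distinct. Now (\ref{lin}) implies (\ref{sum}).

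{\it Step 2.} Take a homogeneous basis of $\widetilde R$ over $R$. Multiplying its elements by nonzero homogeneous elements of $R$, we obtain $R$-linearly independent elements $h_1,\ldots,h_N$ of the same degree $m_0$. Let $\{g_j\}$ be a basis of $R_m$ which computes $\Sigma_m(v)$. The products $h_lg_j\in\widetilde R_{m+m_0}$ are linearly independent, and $\widetilde v(h_lg_j)\geq v(g_j)$ by Lemma~\ref{disc}. So (\ref{sum}) gives
$$
N\Sigma_m(v)\leq m^{n+1}\vol(\Delta)\sum_i\ell_i(\xi)+o(m^{n+1}).
$$
By (\ref{hilb}) and (c) we obtain $S(v)\leq\frac IM\sum_i\ell_i(\xi)$. Finally, (d) and Lemma~\ref{disc} give
$$
I\ell_i(\xi)\leq IB\,A_U(v_i)+\frac n{n+1}\cdot\frac Ia\,v_i(\eta)\leq\max\left\{IB,\ \frac n{n+1}\right\}A_X(v).\qedhere
$$
\end{proof}

\section{Polytopes}\label{pol}

In this section we construct good data. There are two cases, according to whether the line $\{p\}\times\PP^1$ is contained in $\widehat Z$.

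\begin{lem}\label{finite}
Suppose the polynomial $f(p,z)\in\CC[z]$ is nonzero. Then good data exist.
\end{lem}
\begin{proof}
{\it The covering.} Give weight one to $s,y_1,\ldots,y_n$. Let $\Lambda$ be the span of the forms $y_l^e-s^e$, $1\leq l\leq n$. They cut out transversally a set $\Gamma\subset\{s\neq0\}\subset\PP^n$ of $e^n$ points. Put
$$
G_i=p_is^{a_i}+\sum_{l=1}^n(y_l^e-s^e)\,g_{il},\qquad 0\leq i\leq n,
$$
where $g_{il}$ are general forms of degrees $a_i-e$.

Take a point of $\CC^{n+1}$ outside the cone over $\Gamma$. The value of $G$ at this point is a surjective affine function of the coefficients of the $g_{il}$. Therefore, outside this cone the map $G$ has no zeros by a dimension count, and $G\times\mathrm{id}$ is transversal to $\widehat Z$ by generic smoothness.

At a point $(1,y)$ representing an element of $\Gamma$ we have $G=p\neq0$. The differential of $G$ sends the Euler vector to $(a_ip_i)_i\neq0$. Its values on the vectors $\partial/\partial y_l$ can be prescribed freely by the choice of the $g_{il}$. So a general $G$ is \'etale at these points. It follows that $G^{-1}(0)=\{0\}$ and that the equation $F(G;z,w)=0$ defines a smooth hypersurface $Y$ in a $\PP^1$-bundle over $\PP^n$.

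On this bundle let $H$ be the pullback of a hyperplane, and put $D=\{z=0\}$ and $E=\{w=0\}$. The divisor $D\sim aH+E$ is nef and big, $D\cap E=\varnothing$, and $Y\sim kD+cH$. An effective nef and big divisor on a smooth projective variety of dimension at least two is connected. Hence $Y$ is irreducible. We have
$$
H^n\cdot Y=k,\qquad D\cdot H^{n-1}\cdot Y=d.
$$

{\it The curve.} Since $f(p,z)\neq0$, the linear system on $Y$ defined by $\Lambda$ has finitely many base points. At each of them the differentials of its members span a space of dimension at least $n-1$, because $Y$ is a smooth hypersurface in the bundle. Let $\Phi_1,\ldots,\Phi_{n-1}$ be general elements of $\Lambda$. By the Bertini theorem all the intersections
$$
Y_l=Y\cap\{\Phi_1=\ldots=\Phi_l=0\},\qquad l\leq n-1,
$$
are smooth of dimension $n-l$. The divisor $H$ is nef and $H^{n-l}\cdot Y_l>0$. So by induction they are connected. Thus $C=Y_{n-1}$ is a smooth irreducible curve with $D\cdot C=e^{n-1}d$. In particular, $C\not\subset E$.

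Let $J\subset\widetilde R$ be the ideal generated by $\Phi_1,\ldots,\Phi_{n-1}$. Outside the $z$-axis the spectra of $\widetilde R$ and $\widetilde R/J$ are $\CC^\times$-bundles over $Y\setminus E$ and $C\setminus E$. Hence these rings are complete intersections of dimensions $n+1$ and $2$, and they are integral outside a set of dimension at most one. So both are domains. In particular, $G$ is a covering, and $N=a_0\ldots a_n$.

{\it The polytope.} Let $M=e^n$ and let $q_1,\ldots,q_M$ be the points of $\Gamma\times\{\zeta\}\subset U$. They lie on $C$ and map to $q$. As local coordinates at $q_i$ take $\Phi_1,\ldots,\Phi_{n-1}$ and a function that restricts to a local parameter on $C$. Order the vectors $\alpha\in\ZZ^{n-1}$ first by $|\alpha|=\sum\alpha_l$ and then lexicographically. Put $\omega(\alpha)=e|\alpha|$. Let $\Delta$ be the simplex with vertices
$$
0,\quad \frac1e\ee_1,\ \ldots,\ \frac1e\ee_{n-1},\quad \frac d{ae}\ee_n.
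$$
Then $M\vol(\Delta)=d/(n!\,a)=NV$. The barycenter $\xi$ has coordinates $\frac1{(n+1)e},\ldots,\frac1{(n+1)e},B$, and $\omega(\xi)=\frac{n-1}{n+1}$. So (c) and (d) hold.

Take a nonzero $g\in\widetilde R_m$ and the largest $r$ with $g\in J^r$. Write
$$
g=\sum_{|\alpha|=r}g_\alpha\Phi^\alpha,\qquad g_\alpha\in\widetilde R_{m-er}.
$$
Let $\alpha$ be the least exponent with $g_\alpha\notin J$. Since $\widetilde R/J$ is a domain, $g_\alpha$ does not vanish identically on $C$. Hence
$$
\nu_i(g)=\left(\alpha,\ \ord_{q_i}(g_\alpha|_C)\right),\qquad \nu_i(\eta)=\left(0,\ \ord_{q_i}(\eta|_C)\right).
$$
The expression for $g$ has degree at most $(m-er)/a$ in $z$. So $g^a\eta^{m-er}$ is regular at $q_i$, and (a) holds.

The form $w^{m-er}g_\alpha(s,y,z/w)^a$ gives a nonzero section of $\mathcal O_C((m-er)D)$. Its order at $q_i$ is $a$ times the last coordinate of $\widehat\nu_i(g)$. The sum of these $e^n$ orders is at most $(m-er)e^{n-1}d$. Therefore the least of the last coordinates lies between $0$ and $(m-er)\frac d{ae}$. This is (b).
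\end{proof}

\begin{lem}\label{line}
Suppose the polynomial $f(p,z)\in\CC[z]$ is zero. Then good data exist.
\end{lem}
\begin{proof}
{\it The covering.} We have $f_k(p)=0$. So we are in case 2) of Lemma~\ref{normal}, and $p_j=0$. Choose $h$ with $p_h\neq0$. Changing the representative of $q$, we may assume $p_h=1$. There are $n-1$ indices in $\{0,\ldots,n\}\setminus\{h,j\}$. Denote them by $i_0,i_1,\ldots,i_{n-2}$, where $i_0$ has the least weight among them. Put $b=a_{i_0}$ and $b_l=a_{i_l}$ for $l\geq1$.

Take variables $s,t_1,\ldots,t_{n-2},x,y$ of weights $1,b_1,\ldots,b_{n-2},b,c$. Put
$$
G_h=s^{a_h},\qquad G_j=y,\qquad G_{i_0}=p_{i_0}s^b+x,\qquad
G_{i_l}=p_{i_l}s^{b_l}+\varepsilon_ls^{b_l-b}x+t_l,
$$
where $\varepsilon_l\in\CC$ are general. Then $N=a_h$, and the hypersurface $U$ is isomorphic to $\widehat Z\cap\{x_h=1\}$. It is smooth, since this slice is transversal to the $\CC^\times$-orbits. We have
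$$
\widetilde f\equiv y\,\varphi(s,z)+x\,\psi(s,z)+\sum_lt_l\,\varphi_l(s,z)\pmod{(t,x,y)^2},
$$
where $\deg\varphi=d-c$, $\deg\psi=d-b$ and $\varphi(0,z)=z^k$.

At the points $(p,z)$ both $f$ and $\partial f/\partial z$ vanish. If all $\partial f/\partial x_i$ with $i\neq h$ vanished at such a point, then so would $\partial f/\partial x_h$ by the Euler identity. This contradicts quasi-smoothness. Hence at each root of $\varphi(1,z)$ one of the derivatives $\partial f/\partial x_{i_l}$, $0\leq l\leq n-2$, is nonzero. For general $\varepsilon_l$ it follows that $\psi(1,z)$ does not vanish at these roots. Also $s\nmid\varphi$. So $\varphi$ and $\psi$ are coprime, and $y\varphi+x\psi$ is irreducible.

Grade $\CC[s,t,x,y,z]$ by $\ZZ^{n-1}$ so that $t^\alpha x^\beta y^\gamma$ has degree $(\alpha,\beta+\gamma)$ and $s,z$ have degree zero. Order the vectors $(\alpha,r)$ first by $\sum b_l\alpha_l+br$ and then lexicographically. The lowest component of $\widetilde f$ is $y\varphi+x\psi$.

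Take a nonzero $g\in\widetilde R_m$. Represent it by a polynomial of weighted degree $m$ whose lowest component has the largest possible degree $(\alpha,r)$. This component is not divisible by $y\varphi+x\psi$, since otherwise we could subtract a multiple of $\widetilde f$. Write it as $t^\alpha g_0(s,z,x,y)$. Then $g_0$ is a form of degree $r$ in $x,y$, and its weighted degree is
$$
m'=m-\sum b_l\alpha_l.
$$
By the Gauss lemma
$$
\overline g=g_0(s,z,\varphi,-\psi)\neq0,\qquad \deg\overline g=m'+r(d-b-c).
$$
The lowest component of a product of two such representatives is again not divisible by $y\varphi+x\psi$. Hence $\widetilde R$ is a domain and $G$ is a covering.

{\it The valuation.} Let $M=1$ and let $q_1\in U$ be the point $t=x=y=0$, $z=\zeta$. We use the admissible order which extends the order above. Put
$$
b_-=\min\{b,c\},\qquad b_+=\max\{b,c\},\qquad \omega(\alpha,r)=\sum b_l\alpha_l+b_-r.
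$$
For a nonzero weighted form $u(s,z)$ define
$$
o(u)=\ord_\zeta u(1,z)\quad\text{if }\zeta\neq\infty,\qquad o(u)=\frac{\deg u}a-\deg_zu\quad\text{if }\zeta=\infty.
$$
The function $o$ is additive on products, and $0\leq o(u)\leq\deg u/a$. We claim that for suitable local coordinates condition (a) holds and
\begin{equation}\label{val}
\widehat\nu_1(g)=\left(\alpha,\ r,\ o(\overline g)+\theta r\right),\qquad 0\leq\theta\leq\frac{b_+-b_-}a,
\end{equation}
where $\theta$ does not depend on $g$.

{\it Case 1.} $\zeta\neq\infty$. Then $\eta=1$ and (a) is clear. If $\varphi(1,\zeta)\neq0$, take the local coordinates $t,x,z-\zeta$. On $U$ we have $y=-x\psi/\varphi$ up to terms of higher degree in $\ZZ^{n-1}$. So $g=t^\alpha(x/\varphi)^r\overline g$ up to terms of higher degree. If $\varphi(1,\zeta)=0$, then $\psi(1,\zeta)\neq0$. In the local coordinates $t,y,z-\zeta$ we get $g=t^\alpha(-y/\psi)^r\overline g$ up to terms of higher degree. In both situations (\ref{val}) holds with $\theta=0$.

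{\it Case 2.} $\zeta=\infty$. The local equation of $U$ is congruent to $y$ modulo $\eta$. So $t,x,\eta$ are local coordinates, and $\eta$ divides $y$ on $U$. Consider a monomial $s^\sigma z^\rho t^{\alpha'}x^\beta y^\gamma$ of the chosen representative of $g$. Its order along $\{\eta=0\}$ is at least $\gamma-\rho$. Since $a\geq b$, we have
$$
a(\gamma-\rho)\geq\sum b_l\alpha'_l+b(\beta+\gamma)-m\geq\sum b_l\alpha_l+br-m\geq\omega(\alpha,r)-m.
$$
This gives (a). As in Case 1, the lowest component of $g$ is $t^\alpha(x/\varphi)^r\overline g$. So $\nu_1(g)=(\alpha,r,kr-\deg_z\overline g)$. Using $d=ka+c$, we see that the last coordinate of $\widehat\nu_1(g)$ is
$$
kr-\deg_z\overline g+\frac{m'-b_-r}a=o(\overline g)+\frac{b-b_-}a\,r.
$$
The claim is proved.

{\it The polytope.} We have $r\leq m'/b_-$. For $0\leq\rho\leq1/b_-$ put
$$
\beta(\rho)=0\quad\text{if }\rho\leq\frac1{b_+},\qquad\qquad \beta(\rho)=\frac{b_+\rho-1}{b_+-b_-}\quad\text{if }\rho>\frac1{b_+}.
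$$
Choose one of the variables $x,y$ which has weight $b_-$. In $\overline g$ it is replaced by a form $\chi\in\{\varphi,-\psi\}$ of degree $d-b_+$. Put $\kappa=(d-b_+)/a$ and $\mu=o(\chi)$, so that $0\leq\mu\leq\kappa$.

Let $m'>0$ and $\rho=r/m'$. Comparing the weighted degree of $g_0$ with its degree in $x,y$, we see that every monomial of $g_0$ contains the chosen variable with exponent at least $m'\beta(\rho)$. Hence $\overline g$ is divisible by $\chi^{\lceil m'\beta(\rho)\rceil}$. It follows that
$$
\mu m'\beta(\rho)\leq o(\overline g)\leq\frac{\deg\overline g}a-(\kappa-\mu)m'\beta(\rho).
$$
So the last two coordinates of $\widehat\nu_1(g)$ give a point of $m'Q$, where $Q$ is the convex polygon of all $(\rho,\tau)$ with $0\leq\rho\leq1/b_-$ and
$$
\mu\beta(\rho)\leq\tau-\theta\rho\leq\frac{1+\rho(d-b-c)}a-(\kappa-\mu)\beta(\rho).
$$
For $m'=0$ this is also true, because $g_0$ is a constant. Let $\Delta$ be the convex hull of $\{0\}\times Q$ and the points $\ee_l/b_l$, $1\leq l\leq n-2$. Then (b) holds.

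Denote by $Q_0$ the polygon obtained for $\mu=\kappa$ and $\theta=0$. Its vertices are
$$
(0,0),\qquad\left(0,\frac1a\right),\qquad\left(\frac1{b_-},\frac\kappa{b_-}\right),\qquad\left(\frac1{b_+},0\right).
$$
The diagonal from the origin cuts it into triangles of areas $\frac1{2ab_-}$ and $\frac{d-b_+}{2ab_-b_+}$. So $Q_0$ has area $\frac d{2abc}$, and its barycenter is
$$
\rho_0=\frac13\left(\frac1{b_-}+\frac{d-b_+}{d\,b_+}\right),\qquad
\tau_0=\frac1{3a}\left(\frac{d-b_+}{b_-}+\frac{b_+}d\right).
$$
The polygon $Q$ is obtained from $Q_0$ by shifting the vertical segment over $\rho$ by $\theta\rho-(\kappa-\mu)\beta(\rho)\leq\theta\rho$. So $Q$ has the same area, and its barycenter $(\rho_0,\tau_1)$ satisfies $\rho_0\leq\frac2{3b_-}$ and
$$
\tau_1\leq\tau_0+\frac{b_+-b_-}a\rho_0=\frac1{3a}\left(\frac d{b_-}-1+\frac{b_+}d+\frac{b_+-b_-}{b_+}\cdot\frac{d-b_+}d\right)\leq\frac d{3ab_-}.
$$
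The polytope $\Delta$ is an iterated pyramid over $Q$. Therefore
$$
\vol(\Delta)=\frac{d}{n!\,abc\,b_1\ldots b_{n-2}}=a_hV,\qquad
\xi=\frac1{n+1}\left(\frac1{b_1},\ldots,\frac1{b_{n-2}},3\rho_0,3\tau_1\right).
$$
The first equality is (c). All weights are at least $e$, so by (\ref{B}) the coordinates of $\xi$ are at most $B$. Finally, $(n+1)\omega(\xi)=n-2+3b_-\rho_0\leq n$. This is (d).
\end{proof}

\section{K-stable weighted hypersurfaces}

Now we can prove the main results.

\begin{theor}\label{main}
Let $X\subset\PP(a_0,\ldots,a_{n+1})$, $a_0\leq\ldots\leq a_{n+1}$, be a well formed quasi-smooth Fano hypersurface of dimension $n\geq2$, degree $d\geq2a_{n+1}$ and index $I$. Then
$$
\delta(X)\geq\min\left\{\frac{(n+1)a_0a_{n+1}}{Id},\ \frac{n+1}{n}\right\}.
$$
In particular, if $Id<(n+1)a_0a_{n+1}$, then $X$ is K-stable.
\end{theor}
\begin{proof}
Let $v$ be a divisorial valuation of $\CC(X)$. It has a center on the projective variety $Z$. Choose a closed point $q$ of this center. By Lemmas~\ref{finite} and~\ref{line} good data exist. Proposition~\ref{est} gives
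$$
\frac{A_X(v)}{S(v)}\geq\min\left\{\frac1{IB},\ \frac{n+1}n\right\}.
$$
This is the required bound. The last assertion follows from Theorem~\ref{known}.
\end{proof}

\begin{re}
If $a_{n+1}$ divides $d$, then $\widehat Z$ does not meet $\{w=0\}$, and so $\eta=1$. The proof of Proposition~\ref{est} then gives $\delta(X)\geq(n+1)a_0a_{n+1}/(Id)$. This improves the bound of \cite{ST2} by the factor $a_0$.
\end{re}

\begin{theor}\label{one}
Let $X$ be a well formed quasi-smooth Fano weighted hypersurface of dimension $n\geq2$ whose index does not exceed the least weight. For instance, let $X$ have index one. Then $X$ is K-stable, admits a singular K\"ahler--Einstein metric, and has finite automorphism group.
\end{theor}
\begin{proof}
We write $e=a_0$ and $a=a_{n+1}$. By quasi-smoothness $f$ contains a monomial $x_{n+1}^l$ or $x_{n+1}^lx_j$, where $l\geq0$ and $j\leq n$. If $d<2a$, then $l\leq1$. So $d$ is one of the weights or the sum of two of them, and $I\geq ne>e$. This contradicts the assumption. Hence $d\geq2a$.

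Since $d\leq(n+1)a+e-I$, we have
$$
(n+1)ae-Id\geq(e-I)\bigl((n+1)a-I\bigr)\geq0.
$$
If the left hand side is positive, then $\delta(X)>1$ by Theorem~\ref{main}, and Theorem~\ref{known} applies. Otherwise $I=e$ and $a_1=\ldots=a_{n+1}$. Since $X$ is well formed, all weights are then equal to one. So $X$ is a smooth hypersurface of degree $n+1$ in $\PP^{n+1}$. By \cite{Fu1} it is K-stable and K\"ahler--Einstein, and its automorphism group is finite by \cite{BX}.
\end{proof}

\begin{ex}
Theorem~\ref{one} applies to every quasi-smooth member of the 48 infinite series and the 4442 sporadic families of Fano threefolds found in~\cite{JK2}. No generality assumption on the equation is needed.
\end{ex}

\section{Hypersurfaces that are not K-stable}

Let us show that the assumptions of Theorem~\ref{main} can not be relaxed much.

\begin{ex}
Let $d>n+1$ and
$$
X=\{zx_0+x_1^d+\ldots+x_n^d=0\}\subset\PP(1,\ldots,1,d-1).
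$$
Then $I=n$ and $Id<(n+1)(d-1)$. But $\CC^\times$ acts on $X$ by $(x_0,z)\mapsto(tx_0,t^{-1}z)$, so $X$ is not K-stable. Thus the condition $d\geq2a_{n+1}$ can not be dropped.
\end{ex}

Unstable hypersurfaces of the following kind appear in~\cite{CFST}.

\begin{ex}
Let $n>a\geq4$, $d=2a+1$ and
$$
X=\{z^2x_0+x_0^d+x_1^d+\ldots+x_n^d=0\}\subset\PP(1,\ldots,1,a).
$$
Then $I=n-a$. The inequality $Id<(n+1)a$ is equivalent to $n<2a$. In this range $X$ is K-stable by Theorem~\ref{main}.

Let $v$ be induced by the order of vanishing at the origin of the orbifold chart $z=1$. Then $A_X(v)=n$, $v(x_0)=d$ and $v(x_i)=1$ for $1\leq i\leq n$. The associated graded ring of $R$ is $\CC[x,z]/(z^2x_0+x_1^d+\ldots+x_n^d)$. Its bigraded Hilbert series is
$$
\frac{1-t^du^d}{(1-t^a)(1-tu^d)(1-tu)^n}.
$$
This gives $S(v)=I(n+d-1)/(n+1)$, and hence
$$
\delta(X)\leq\frac{n(n+1)}{(n-a)(n+2a)}.
$$
For $n=2a+3$ the right hand side is less than one, so $X$ is not K-semistable~\cite{BJ,Fu2}. For these hypersurfaces the ratio $Id/((n+1)a_0a_{n+1})$ tends to one as $a\to\infty$. So there is no $\varepsilon>0$ for which the condition $Id<(n+1)a_0a_{n+1}$ in Theorem~\ref{main} can be replaced in all dimensions by $Id<(1+\varepsilon)(n+1)a_0a_{n+1}$.
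\end{ex}

Theorem~\ref{one} also covers the hypersurfaces of index two with $a_0\geq2$. For $a_0=1$ our bound is not sufficient in general, and we do not know the answer to the following question.

\begin{quest}
Is every well formed quasi-smooth Fano weighted hypersurface of index two and dimension at least three K-stable?
\end{quest}

\begin{thebibliography}{99}

\bibitem{AZ} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022).

\bibitem{Ar} C.~Araujo, \emph{K\"ahler--Einstein metrics for some quasi-smooth log del Pezzo surfaces}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem{BJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem{BX} H.~Blum and C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).

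\bibitem{CFST} L.~Campo, K.~Fujita, T.~Sano and L.~Tasin, \emph{K-stability of Fano weighted hypersurfaces via plt flags and convex geometry}, preprint.

\bibitem{CO} L.~Campo and T.~Okada, \emph{K-stability of Fano threefold hypersurfaces of index 1}, preprint, 2024.

\bibitem{CPS1} I.~Cheltsov, J.~Park and C.~Shramov, \emph{Exceptional del Pezzo hypersurfaces}, J. Geom. Anal. \textbf{20} (2010).

\bibitem{CPS2} I.~Cheltsov, J.~Park and C.~Shramov, \emph{Delta invariants of singular del Pezzo surfaces}, J. Geom. Anal. \textbf{31} (2021).

\bibitem{DK} J.-P.~Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001).

\bibitem{Fu1} K.~Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem{Fu2} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\QQ$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).

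\bibitem{FO} K.~Fujita and Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem{IF} A.~R.~Iano-Fletcher, \emph{Working with weighted complete intersections}, in: Explicit birational geometry of 3-folds, Cambridge Univ. Press, 2000.

\bibitem{JK1} J.~M.~Johnson and J.~Koll\'ar, \emph{K\"ahler--Einstein metrics on log del Pezzo surfaces in weighted projective 3-spaces}, Ann. Inst. Fourier \textbf{51} (2001).

\bibitem{JK2} J.~M.~Johnson and J.~Koll\'ar, \emph{Fano hypersurfaces in weighted projective 4-spaces}, Experiment. Math. \textbf{10} (2001).

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{LTW} C.~Li, G.~Tian and F.~Wang, \emph{The uniform version of Yau--Tian--Donaldson conjecture for singular Fano varieties}, Peking Math. J. \textbf{5} (2022).

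\bibitem{ST1} T.~Sano and L.~Tasin, \emph{On K-stability of Fano weighted hypersurfaces}, Algebr. Geom. \textbf{11} (2024).

\bibitem{ST2} T.~Sano and L.~Tasin, \emph{Delta invariants of weighted hypersurfaces}, preprint, 2024.

\end{thebibliography}

\end{document}
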